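# The Sato–Tate conjecture for abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Sato–Tate conjecture for every abelian surface over a totally real field whose geometric endomorphism ring is $\mathbf Z$. This completes the proof of the conjecture for abelian surfaces over $\mathbf Q$. We use a converse theorem involving only twists of regular weight, a connectedness argument for Hecke algebras, and Cohen's theorem on idempotent measures.

## 1. Introduction

### 1.1. The main theorems

Let $A$ be an abelian surface over a number field. For a place $v$ of good reduction, write $\theta_v$ for the conjugacy class in $\mathrm{USp}(4)$ with the same eigenvalues as $q_v^{-1/2}\mathrm{Frob}_v$ on $H^1(A)$. We prove the following in §5.3.

**Theorem A.** *Let $A$ be an abelian surface over a totally real field $F$, with $\mathrm{End}(A_{\overline F})=\mathbf Z$.*

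1. *For every nontrivial irreducible representation $r$ of $\mathrm{USp}(4)$, the product $L(s,A,r)=\prod_v\det(1-r(\theta_v)q_v^{-s})^{-1}$ extends meromorphically to $\mathbf C$, and is holomorphic and nonzero for $\mathrm{Re}\,s\ge1$.*
2. *The classes $\theta_v$ are equidistributed for the Haar measure of $\mathrm{USp}(4)$.*

The corresponding theorem for elliptic curves was proved in the series of papers beginning with [CHT] and ending with [BLGHT]. There are 34 Sato–Tate groups of abelian surfaces over $\mathbf Q$ [FKRS], and Johansson [Joh] and N. Taylor [Tay] treated the 33 proper subgroups of $\mathrm{USp}(4)$. Theorem A supplies the generic case. Thus **the Sato–Tate conjecture holds for every abelian surface over $\mathbf Q$.**

Our starting point is the work of Boxer, Calegari, Gee and Pilloni. They prove that abelian surfaces over totally real fields are potentially modular [BCGP21], and that a positive proportion of those over $\mathbf Q$ are modular [BCGP25]. This controls $L(s,A,r)$ for a few small $r$. As $r$ grows, so do the multiplicities of the Hodge–Tate weights, and the available automorphy lifting theorems no longer apply. We reach the remaining $r$ through the following case of functoriality.

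**Theorem B.** *Let $E$ be a CM field, and let $\tau,\tau'$ be cuspidal automorphic representations of $\mathrm{GL}_d(\mathbf A_E)$ and $\mathrm{GL}_{d'}(\mathbf A_E)$ which are tempered at every place. Then $\tau\boxtimes\tau'$ is automorphic.*

Earlier results cover $\mathrm{GL}_2\times\mathrm{GL}_2$ [Ram], $\mathrm{GL}_2\times\mathrm{GL}_3$ [KS], and certain regular algebraic representations of $\mathrm{GL}_2\times\mathrm{GL}_n$ [AD].

### 1.2. Leaving regular weight

We prove a converse theorem in which one twists only by regular algebraic conjugate self-dual cuspidal (RACSDC) representations. Suppose that $\pi\boxtimes\pi'$ is automorphic for such $\pi,\pi'$. Then $L(s,\tau\times\pi\times\pi')$ is a Rankin–Selberg $L$-function, and varying $\pi'$ shows that $\tau\boxtimes\pi$ is automorphic. Now $L(s,\tau\times\tau'\times\pi)$ is a Rankin–Selberg $L$-function, and varying $\pi$ gives Theorem B.

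As in the theorems of Cogdell and Piatetski-Shapiro [CPS], the task is to show that a Whittaker series is automorphic. The twists give a summation formula on $\mathrm U(N,N)$. From it we deduce that the rational translates of the Whittaker series vary continuously in an adelic topology.

### 1.3. Congruences

In regular weight, we join $\pi$ to an induced representation by congruences along which the automorphy of $\pi\boxtimes\pi'$ propagates. This strategy is due to Dieulefait; see [DP], which also relates it to the connectedness of Hecke algebras. We force large residual images by auxiliary ramification, following Khare–Wintenberger [KW].

Potential diagonalizability is available in few cases (see [BLL]). We therefore construct one space of forms in which *every* congruence, at every prime, can be used. Its Hecke algebra is connected by a variant of Mazur's argument [Maz, II.10.6], with a positive definite lattice in place of a polarized Jacobian.

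### 1.4. Identifying the measure

Theorem B shows that the $\theta_v$ have a limiting distribution with integral moments. It does not say how the tensor powers decompose, and no Galois representations are known to exist for their constituents. We identify the distribution using Cohen's theorem [Coh] and the fact that cuspidal representations form an orthonormal basis of a lattice.

### 1.5. An outline of the paper

§2 proves the converse theorem. §3, which is independent of §2, treats tensor products in regular weight. §4 combines them to prove Theorem B. §5 determines the measure and proves Theorem A.

### 1.6. The work of Arthur

We use [BCGP21] and [Mok]. These rest on the endoscopic classification, and hence on the twisted weighted fundamental lemma, as discussed in the introduction to [BCGP25]. Our results inherit this dependence.

### 1.7. Notation and conventions

CM fields $E$ are imaginary, with maximal real subfield $E^+$. An automorphic representation of $\mathrm{GL}_d$ is *tempered* if it is an isobaric sum of cuspidal representations that are tempered at every place. The local Langlands correspondence defines $\tau_w\boxtimes\tau'_w$. We say that $\tau\boxtimes\tau'$ is *automorphic* if some isobaric representation has these components at all places. We freely use the analytic properties of Rankin–Selberg $L$-functions, strong multiplicity one, and solvable base change [AC].

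RACSDC representations $\pi$ will have odd rank. They are tempered, and satisfy local-global compatibility everywhere [Car]. We normalize their Galois representations $r_p(\pi)$ so that $r_p(\pi)^c\cong r_p(\pi)^\vee$. *Weight zero* means that the Hodge–Tate weights are the consecutive integers centred at $0$.

## 2. A converse theorem

In §2.2 we recall the integrals for $\mathrm U(2N-1)\times\mathrm{GL}_N$. We derive a summation formula in §2.3, and use it in §§2.4–2.5 to construct an automorphic function.

### 2.1. The statement

Fix a CM field $E$ and $N\ge2$. In this section $F=E^+$ and $n=2N-1$.

**Definition 2.1.1.** Let $\mathcal Q$ be a nonempty finite set of primes split completely in $E$, and let $S$ be the set of places of $F$ above $\mathcal Q\cup\{\infty\}$. For each $v\in S$ choose a place $w\mid v$ of $E$. If $w$ is finite, choose a unitary supercuspidal representation of $\mathrm{GL}_n(E_w)$. If $w$ is infinite, choose integers $k_{w,1}>\dots>k_{w,n}$.

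The associated *family* $\mathcal F$ consists of the RACSDC representations $\pi$ of $\mathrm{GL}_n(\mathbf A_E)$ for which $\pi_w$ is an unramified twist of the chosen supercuspidal, or has parameter $\bigoplus_i(z/\bar z)^{k_{w,i}}$, respectively. Its *gap* is $\min(k_{w,i}-k_{w,i+1})$.

Let $\Pi=\bigotimes\Pi_w$ be an irreducible admissible representation of $\mathrm{GL}_N(\mathbf A_E)$, with tempered components and central character trivial on $E^\times$. We call $(\Pi,\pi)$ *nice* if, for all large finite sets $T$ of places, the two $L$-functions below are entire, grow at most exponentially in vertical strips, and satisfy
$$L^T(s,\Pi\times\pi)=\prod_{w\in T}\gamma(s,\Pi_w\times\pi_w,\psi_w)\cdot L^T(1-s,\Pi^\vee\times\pi^\vee).$$

**Theorem 2.1.2.** *There is a constant $\kappa(N,E)$ with the following property. Suppose that $\mathcal F$ has gap at least $\kappa(N,E)$, and that $(\Pi\otimes\chi,\pi)$ is nice for all $\pi\in\mathcal F$ and all Hecke characters $\chi$ of finite order. Then there is an isobaric sum $\Sigma$ of unitary cuspidal representations with $\Sigma_w\cong\Pi_w$ for all finite $w$ not above $\mathcal Q$.*

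Choose a split place $v_1=w_1w_1^c\notin S$, of odd residue characteristic, at which $\Pi$ is unramified. After twisting, we may assume that $\Pi_{w_1^c}$ is unramified and that $\Pi_{w_1}$ is the twist of an unramified representation by a ramified tame character $\chi_1$. Since $v_1$ can be varied, we may ignore the places with the same residue characteristic as $v_1$.

The letter $C$ denotes positive constants depending only on $N$ and $E$. We write $\|\cdot\|\ge1$ for the usual adelic heights.

### 2.2. Rankin–Selberg integrals

Give $V=E^N\oplus E^N$ the Hermitian form $\langle(x,y),(x',y')\rangle=xy'^*+yx'^*$. Its unitary group $H$ acts on the right and contains
$$m(a):(x,y)\mapsto(xa,ya^{*-1}),\qquad u(b):(x,y)\mapsto(x,y+xb),\qquad J:(x,y)\mapsto(y,x),$$
where $b^*=-b$. The elements $m(a)u(b)$ form the stabilizer $Q$ of $L=0\oplus E^N$.

Put $x_0=(0,\dots,0,1)$, with stabilizer $P\subset\mathrm{GL}_N$, and let $U_N\subset P$ be the upper unipotent subgroup. The stabilizer $G\subset H$ of $e_0=(x_0,x_0)$ is a quasi-split unitary group in $n$ variables. By Witt's theorem $H(F)=Q(F)G(F)$. The group $G\cap Q$ surjects onto $P$, and the preimage $U_G$ of $U_N$ is a maximal unipotent subgroup of $G$.

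For $v\in S$, the data defining $\mathcal F$ determine a generic supercuspidal or discrete series representation $\sigma_v$ of $G(F_v)$. Given $K_0$, a sufficiently large gap ensures that the $K$-finite matrix coefficients of the archimedean $\sigma_v$ are integrable against $\|g\|^{K_0}$ [TV]. We will specify $K_0=K_0(N,E)$ in §2.4.

Let $I(s)$ consist of the functions with $f(m(a)u(b)g)=|\det a|^{s+(N-1)/2}\Pi(a)f(g)$. Define $I'(s)$ in the same way using $\Pi'=\Pi^{c,\vee}$. Let $M_v(s):I_v(s)\to I'_v(1-s)$ be the intertwining operator with Shahidi's normalization. Write $W_\phi$ for the Whittaker function of a vector $\phi$.

If $W$ is a Whittaker function of a tempered generic representation of $G(F_v)$ with base change $\pi_v$, set
$$Z(s,W,f_s)=\int_{U_G(F_v)\backslash G(F_v)}W(g)\,W_{f_s(g)}(1)\,dg .$$
We use the following facts [MS], [CW].

* **(RS1)** For unramified data, $Z=L(s,\Pi_v\times\pi_v)/L(2s,\Pi_v,\mathrm{As})$.
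* **(RS2)** $Z$ converges for $\mathrm{Re}\,s>0$, and is nonzero for suitable data.
* **(RS3)** $Z(1-s,W,M_v(s)f_s)=\Gamma_v(s)Z(s,W,f_s)$. Here $\Gamma_v(s)$ equals $\prod_{w\mid v}\gamma(s,\Pi_w\times\pi_w,\psi_w)$, up to elementary factors whose global product is $1$.

The range in (RS2) follows from the standard estimates for tempered Whittaker functions. On the torus element mapping to $\mathrm{diag}(t,1)\in P$, the modulus characters cancel. What remains is $|\det t|^{\mathrm{Re}\,s}$ times logarithms, with rapid decay outside $|t_1|\ll\dots\ll|t_{N-1}|\ll1$.

At infinite places, [CW] constructs $\Gamma_v$ in our case but does not evaluate it in general. We need it only for the integrable representation $\sigma_v$, where the usual global argument applies. Work over $\mathbf Q(i)/\mathbf Q$. There $\Pi_v$ is the infinite component of an isobaric sum of distinct Hecke characters, and a Poincaré series gives a globally generic cusp form with infinite component $\sigma_v$. Its integral against the Eisenstein series on $H$ unfolds to $\prod Z$, since cuspidality kills the degenerate terms of the Fourier expansion on $P$. All the finite factors are known. Comparing the functional equation of the Eisenstein series with Shahidi's functional equation therefore gives the stated value of $\Gamma_v$.

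Fix a finite set $T\supset S\cup\{v_1\}$ containing all ramified places. A *pair* $(f_s,f'_s)$ consists of pure tensors with $f'_{v,1-s}=M_v(s)f_{v,s}$, subject to these conditions.

* For $v\notin T$, the sections $f_{v,s}/L(2s,\Pi_v,\mathrm{As})$ and $f'_{v,s}/L(2s,\Pi'_v,\mathrm{As})$ are polynomial in $q_v^{\pm s}$. For almost all $v$ they are the normalized spherical sections.
* For finite $v\in T$, both sections are polynomial in $q_v^{\pm s}$.
* For infinite $v$, both are entire, and all their seminorms are $O(e^{-|\mathrm{Im}\,s|^2/2})$ in vertical strips.

Pairs are stable under translation by $H(\mathbf A)$ and under multiplication by $\lambda^s$ for $\lambda>0$. At $v\in T$, any $K$-finite flat section becomes admissible after multiplication by a scalar function of $s$. At a finite place, use a polynomial clearing the poles of $M_v(s)$. At an infinite place, the entries of $M_v(s)$ on a $K$-type are built from gamma and rational functions, so use $e^{s^2}$ times a polynomial and reciprocal gamma factors.

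Given a pair, put $f(g)=\int_{\mathrm{Re}\,s=\sigma}f_s(g)\,ds$ for any $\sigma\ge1$, and define $f'$ similarly.

### 2.3. A summation formula

Set
$$\Lambda(\phi)=\sum_{\delta\in U_N(E)\backslash P(E)}W_\phi(\delta),\qquad \Lambda_x=\Lambda\circ\Pi(\gamma)\quad\text{for }x=x_0\gamma,\ \gamma\in\mathrm{GL}_N(E).$$
Define $\Lambda'_x$ on $\Pi'$ in the same way. The gauge estimates (see [CPS]) give $\sum_\delta|W_\phi(\delta a)|\ll\|a\|^C$.

Let $\mathrm{ht}(\gamma)$ be the height of the subspace $L\gamma$. There are $O(Y^C)$ cosets in $Q(F)\backslash H(F)$ of height at most $Y$. Coordinates on Schubert cells provide representatives with $\|\gamma\|\ll\mathrm{ht}(\gamma)^C$. The Iwasawa decomposition gives, for every $\sigma\ge1$,
$$|\Lambda_x(f(\gamma g))|\ll_\sigma\|x\|^C\,\|g\|^{C\sigma}\,\mathrm{ht}(\gamma)^{C-\sigma}.\tag{2.3.1}$$

Write $x(e)$ for the first coordinate of $e\in V$. For anisotropic $e$, define
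$$\Theta_e(f)(g)=\sum_{\gamma\in Q(F)\backslash H(F)}\Lambda_{x(e\gamma^{-1})}(f(\gamma g)),$$
and define $\Theta_e(f')$ similarly. These series converge absolutely and are $O(\|g\|^C)$. They satisfy $\Theta_e(f)(\gamma g)=\Theta_{e\gamma}(f)(g)$ for $\gamma\in H(F)$.

Let $c=\bigotimes_{v\in S}c_v$, where $c_v$ is a translate of a $K$-finite matrix coefficient, cut off to $|\det|=1$ when $v$ is finite. We take these so that $\varphi\mapsto\int c(g')\varphi(\,\cdot\,g'^{-1})\,dg'$ kills all irreducible unitary representations other than unramified twists of $\bigotimes\sigma_v$.

**Proposition 2.3.2.** *Let $e\in V$ and $h\in H(F_S)$ satisfy $eh\in E_S^\times e_0$. Then, for every pair,*
$$\int_{G(F_S)}c(g')\bigl(\Theta_e(f)-\Theta_e(f')\bigr)(hg')\,dg'=0 .$$

*Proof.* For $\lambda\in F^\times$, the similitude $(x,y)\mapsto(x,\lambda y)$ normalizes $Q$ and centralizes its Levi subgroup. It commutes with the $M_v(s)$ up to scalars with product $1$. Together with $H(F)$, these similitudes act transitively on anisotropic vectors. After conjugating and translating the pair, our integral is therefore a value of
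$$\Xi(g)=\int c(g')\bigl(\Theta_{e_0}(f)-\Theta_{e_0}(f')\bigr)(gg')\,dg',\qquad g\in G(F)\backslash G(\mathbf A).$$

The function $\Xi$ has moderate growth. It is cuspidal, because $c_v$ is a cusp form for finite $v\in S$. So it suffices to show that $\Theta_{e_0}(f)-\Theta_{e_0}(f')$ integrates to zero against each factorizable cusp form $\varphi$ with the prescribed components at $S$.

Unfolding gives
$$\int_{G(F)\backslash G(\mathbf A)}\varphi\,\Theta_{e_0}(f)=\int_{\mathrm{Re}\,s=\sigma}\prod_vZ(s,W_{\varphi,v},f_{v,s})\,ds,$$
and likewise for $f'$. Both sides vanish unless $\varphi$ is generic. In that case its base change $\pi$ belongs to $\mathcal F$, and its local components are tempered [Mok], [Car].

By (RS1), (RS2) and niceness, both integrands are holomorphic and decay rapidly in $1/2\le\mathrm{Re}\,s\le\sigma$. By (RS3) and niceness, $s\mapsto1-s$ interchanges them. Moving both contours to $\mathrm{Re}\,s=1/2$ proves the proposition. ∎

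We now fix the data at $S$. For each pure tensor $\phi^S\in\Pi^S$ there are admissible sections away from $S$ with $f^S_s(1)=\eta(s)\phi^S$. Here $\eta(s)$ is $L^T(2s,\Pi,\mathrm{As})$ times the polynomials clearing poles, and is independent of $\phi^S$. For $v\notin T$ one uses translates of the spherical section by the Levi subgroup. Put
$$\phi_S=\int_{\mathrm{Re}\,s=\sigma}\int\eta(s)\,c(g')f_{S,s}(g')\,dg'\,ds,\qquad\phi=\phi_S\otimes\phi^S .$$
The vector $\phi_S$ is only finitely differentiable. Expressions involving it are interpreted by taking the integrals outside, which (2.3.1) permits.

We can arrange that $W_{\phi_S}(1)\ne0$. Indeed, choose $K$-finite data with $Z(s,W,f_{S,s})\ne0$, and choose $c$ so that its convolution fixes $W$. Replacing $f_{S,s}$ by $\int c(g')f_{S,s}(\,\cdot\,g')\,dg'$ then leaves $Z$ unchanged. So the latter function has a nonzero Whittaker value at some point of $G(F_S)$. Translate $c$ so that this point is $1$. Finally, multiply $f_{S,s}$ by a suitable $\lambda^s$ so that the integral over $s$ is nonzero.

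At $v_1$ we have $H(F_{v_1})=\mathrm{GL}_{2N}(F_{v_1})$. Let $\mathcal J$ be the parahoric subgroup attached to $Q$, with the character given by $\chi_1\circ\det$ on its first block. We take the section supported on $Q\mathcal J$ that transforms by this character, with $\phi_{v_1}$ the twist of the spherical vector.

Then $f'_{v_1}$ has the same equivariance, and **it is supported on subspaces transverse to $L$.** To see this, consider the double coset on which the reductions of the two subspaces meet in dimension $i$. A nonzero value there would give a vector in an unramified representation on which an Iwahori subgroup acts by $(\chi_1,\dots,\chi_1,1,\dots,1)$, with $i$ entries $\chi_1$. This forces $i=0$.

Fix a central element $z_1$ of the Levi subgroup at $v_1$ such that translation by $z_1^k$ shrinks the support of $f_{v_1}$ to subspaces congruent to $L$ modulo $v_1^k$. Translation by the Levi subgroup preserves the transversality of the support of $f'_{v_1}$.

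### 2.4. Continuity

Choose small neighbourhoods $\Omega_1,\Omega_2$ of $x_0$ in $E_S^N$. Choose a smooth map $a:\Omega_1\to\mathrm{GL}_N(E_S)$ with $x\,a(x)=x_0$ and $a(x_0)=1$. For $x\in E^N$ and $g\in\mathrm{GL}_N(\mathbf A_E)$ with $xg_S\in\Omega_1$, define
$$\Phi(x,g)=\Lambda_x\bigl(\Pi(g\,a(xg_S))\phi\bigr).$$
Then $\Phi(x,\gamma g)=\Phi(x\gamma,g)$ for $\gamma\in\mathrm{GL}_N(E)$.

**Proposition 2.4.1.** *Let $p$ be a prime not below $S\cup\{v_1\}$. Then $\Phi$ extends continuously to the pairs $(x,g)$ with $x\in(\mathbf A_E^p)^N$ and $xg_S$ near $x_0$. When the finite parts of $x$ and $g$ remain in compact sets, the extension is bounded by a power of $\|g_\infty\|$.*

*Proof.* The data are locally constant in the finite part of $g$, so we fix that part. All implied constants below are polynomially bounded in $\|g_\infty\|$.

Let $\mathfrak K$ be a small coset of a compact open subgroup of $(\mathbf A_E^{p,\infty})^N$. Put $D=p^j$, and let $X_j$ be the set of $x\in E^N$ which lie in $\mathfrak K$ and for which $Dx$ is integral at $p$. For large $j$, this is a translate of a lattice in $E_\infty^N$ of mesh $\asymp D^{-1}$. We will approximate $\Phi$ on $X_j$ by a continuous function $\Phi_j$ on $E_\infty^N\times\mathfrak K$.

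*Step 1: choice of data.* For $\varepsilon=(x,y)\in\Omega_1\times\Omega_2$, let $t\in F_S^\times$ be the square root near $1$ of $\langle\varepsilon,\varepsilon\rangle/\langle e_0,e_0\rangle$. The vectors $\varepsilon\,m(ta(x))$ and $te_0$ have the same first coordinate and the same length. So there is an element
$$h_\varepsilon=m(ta(x))\,u(b(\varepsilon)),\qquad\varepsilon h_\varepsilon=te_0,$$
depending smoothly on $\varepsilon$. We may assume that $h_\varepsilon$ fixes our convolved sections at the finite places of $S$.

Let $e=(x,y)$ satisfy $\varepsilon=e\,m(g_S)\in\Omega_1\times\Omega_2$. Define
$$f_{e,k}(\gamma)=\int c(g')\,f(\gamma\,m(g)z_1^kh_\varepsilon g')\,dg',$$
and define $f'_{e,k}$ similarly. Here we first rescale the pair by a constant times $\lambda^s$, to cancel the powers of $|\det|$ and the central character values of $t$ and $z_1^k$. Then $\Lambda_x(f_{e,k}(1))=\Phi(x,g)$, independently of $y$ and $k$.

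*Step 2: truncation.* Put $R=q_{v_1}^k$, and suppose that $e$ is rational with $\|e\|\ll D^C$. Proposition 2.3.2 says that
$$\sum_\gamma\Lambda_{x(e\gamma^{-1})}(f_{e,k}(\gamma))=\sum_\gamma\Lambda'_{x(e\gamma^{-1})}(f'_{e,k}(\gamma)).$$

The rescaled sections $f_{v_1}$ are bounded on the maximal compact subgroup, uniformly in $k$. Thus the terms on the left are $O(D^C\mathrm{ht}(\gamma)^{C-\sigma})$. Every nonzero term other than $\gamma=1$ has $\mathrm{ht}(\gamma)\gg R^{1/C}$, by the product formula.

The terms on the right are $O(D^CR^{C\sigma}\mathrm{ht}(\gamma)^{C-\sigma})$. They can therefore be truncated at a power of $R$ that is independent of $\sigma$. By transversality, only the cosets $\gamma=Ju(b)$ occur, and for these $x(e\gamma^{-1})=y-xb$.

Take $R\asymp D^\delta$, with $\delta>0$ small in terms of $N$ and $E$. For any $K$, taking $\sigma$ large gives
$$\Phi(x,g)=\sum_{b\in\mathcal B_j}\Lambda'_{y-xb}\bigl(f'_{(x,y),k}(Ju(b))\bigr)+O(D^{-K}).\tag{2.4.2}$$
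Here $\mathcal B_j$ is independent of $(x,y)$. Its elements have denominators and archimedean entries at most $D^{1/10}$.

*Step 3: averaging.* Average (2.4.2) over those $y\in E^N$ which are integral outside $S$ and $p$, and for which $D^2y$ is integral at $p$. Use the weight $\rho(yg_S^{*-1})$, where $\rho\ge0$ is a bump function supported in $\Omega_2$ and equal to $1$ near $x_0$. The total weight is at least $1$ once $D\gg\|g_\infty\|^C$.

Substitute $z=y-xb$. For $x\in X_j$, the vector $D^2xb$ is integral at $p$. So the condition at $p$ becomes a condition on $z$ alone. All the remaining dependence on $x$ makes sense for $x\in E_\infty^N\times\mathfrak K$.

We obtain a function $\Phi_j$ with $\Phi=\Phi_j+O(D^{-K})$ on $X_j$. It is a sum of $O(D^C)$ terms indexed by $(b,z)$. On $\mathfrak K$, each term is periodic modulo an integer $O(D^{1/10})$ prime to $p$. By (2.3.1) with $\sigma=1$, its archimedean derivatives of order $i$ are $O_i(D^{C+i/10})$. The exponent $C$ is independent of $i$: differentiating $h_\varepsilon$ costs only powers of $\|g'\|$ and $|s|$, and the chain rule costs powers of $b$.

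*Step 4: convergence.* Let $\Psi$ be $\Phi_{j+1}-\Phi_j$, multiplied by a fixed cutoff in $xg_S$. Then $\Psi=O(D^{-K})$ on $X_j$.

Expand $|\Psi|^2$ into products of two terms. Splitting $X_j$ according to the periods of these terms gives cosets of lattices of mesh $O(D^{-4/5})$. On each coset, compare the Riemann sum with the integral by Poisson summation, integrating by parts $i$ times. This gives
$$\|\Psi\|^2_{L^2(E_\infty^N\times\mathfrak K)}\ll D^{-2K}+D^{C-i/2}.$$

The Fourier expansion of $\Psi$ on $\mathfrak K$ involves $O(D^C)$ characters, and its archimedean Lipschitz constant is $O(D^C)$. With $d=\dim_{\mathbf R}E_\infty^N$, it follows that
$$(\sup|\Psi|)^{d+2}\ll D^C\|\Psi\|_{L^2}^2 .$$
Choose $K$ and $i$, in terms of $N$ and $E$, so that $\sup|\Psi|\ll D^{-1}$. These choices determine $\sigma$, then $K_0$, and then $\kappa(N,E)$.

The $\Phi_j$ therefore converge uniformly, locally uniformly in $g$. Their limit equals $\Phi$ on $\bigcup_jX_j$. Starting the sequence at $D\asymp\|g_\infty\|^C$ gives the growth bound. ∎

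### 2.5. Proof of Theorem 2.1.2

Define $\mathbf F_\phi(g)=\Phi(x_0(g^p)^{-1},g)$. This is a continuous function of moderate growth on $\mathrm{GL}_N(E)\backslash\mathrm{GL}_N(\mathbf A_E)$.

Suppose that $g\in\mathbf A_E^\times P(\mathbf A_E)\mathrm{GL}_N(E_p)$. Then $x_0(g^p)^{-1}$ is a limit of vectors $\xi x_0$ with $\xi\in E^\times$. Since $\Lambda_{\xi x_0}=\Lambda$, we obtain
$$\mathbf F_\phi(g)=\Lambda(\Pi(g)\phi).\tag{2.5.1}$$
In particular, the Whittaker coefficient of $\mathbf F_\phi$ at $1$ is $W_\phi(1)$, which is nonzero for suitable $\phi^S$.

By weak approximation on $\mathbf P^{N-1}$, the set $\mathrm{GL}_N(E)\mathbf A_E^\times P(\mathbf A_E)$ is dense. Hence (2.5.1) shows that $\mathbf F_\phi$ is independent of $p$, is linear in $\phi$, and is equivariant under $\mathrm{GL}_N(E_p)$ for every permitted $p$. After convolving at the excluded places, we have embedded $\bigotimes_p\Pi_p$ in the functions of uniform moderate growth.

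Some cuspidal component of this embedding, along a Levi subgroup $M$, is nonzero [MW, I.3.4]. Consider it as a function on the split centre $A_M\cong\mathbf R^r$. Jacquet modules have finite length, so this function is finite under translation by $(\log q_w)\mathbf Z^r$ for two places $w$ of different residue characteristics. These lattices generate a dense subgroup, so the function is an exponential polynomial.

It follows that the $\Pi_w$ are constituents of the representation induced from a single cuspidal representation of $M$. Temperedness at an unramified place makes that cuspidal representation unitary. The induced representation is then irreducible, and we take it to be $\Sigma$. ∎

## 3. Tensor products in regular weight

The goal of this section is Theorem 3.3.1. We first collect the lifting theorems and local results that we need. We then move the problem into a space of forms in which every congruence is useful, and show that its Hecke algebra is connected.

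### 3.1. Automorphy lifting theorems

Let $m$ be odd and $\ell>2(m+1)$, with $\zeta_\ell\notin E$. Suppose that $r=r_\ell(\pi)$ has dimension $m$ and is potentially diagonalizable above $\ell$, and that $\bar r|_{G_{E(\zeta_\ell)}}$ is irreducible. We use two results from [BLGGT].

* **(L1)** (Theorem 4.2.1.) Every conjugate self-dual lift of $\bar r$ which is unramified almost everywhere, and is regular and potentially diagonalizable above $\ell$, is automorphic.
* **(L2)** (Theorem 4.4.1.) Take a finite set of places split over $E^+$, containing those above $\ell$ and those where $\bar r$ ramifies. Prescribe local lifts there, compatible with duality, which are regular and potentially diagonalizable above $\ell$. Then $\bar r$ has an RACSDC lift, unramified elsewhere, lying on the same local components.

Fontaine–Laffaille representations and sums of crystalline characters are potentially diagonalizable, and this property is preserved by tensor products.

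Let $K$ be a nonarchimedean completion of a number field. Consider two pure $p$-adic representations of $G_K$, regular and de Rham if $K$ has residue characteristic $p$. Call them *linked* if, over some finite extension of $K$, they have lattices with trivial reduction lying on a common geometric component of the lifting ring. In residue characteristic $p$ we use the semistable lifting ring.

Pure representations give smooth points [BLGGT, Lemma 1.3.2], [All]. Changing the lattice does not change the component after a further extension, by the proof of [BLGGT, Lemma 1.4.1]. Linkage is therefore an equivalence relation. It is preserved by tensoring with a fixed pure representation, provided the products are regular.

**Proposition 3.1.1.** *Let $p$ be any prime and $m$ odd. Let $r_1,r_2:G_E\to\mathrm{GL}_m(\overline{\mathbf Q}_p)$ be conjugate self-dual, unramified almost everywhere, and linked at every finite place. Suppose that $\bar r_1\cong\bar r_2$, and that $\bar r_1(G_{E(\zeta_p)})$ is adequate in the sense of* [Tho17, Definition 2.20]. *If $r_1$ is automorphic, so is $r_2$.*

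*Proof.* After a solvable base change preserving the residual image, the linkages hold over the base field. If the representations are crystalline, the result is [Tho17, Theorem 5.1]. Its oddness condition at $p=2$ is empty because $m$ is odd.

In the semistable case, take Iwahori level above $p$ in that proof, and use the semistable lifting rings. The proof uses three properties of the local rings above $p$, and all three remain true:

* they are reduced, $p$-torsion free, and equidimensional of the same dimension as the crystalline rings [Kis];
* the Galois representations attached to the space of forms factor through them [Car];
* the point $r_1$ lies on a unique component [All].

The patched module therefore has full depth, and its support is a union of components. One of these contains both $r_1$ and $r_2$. ∎

### 3.2. Components of local lifting rings

For $a\in\{0,\dots,q-1\}^n$, consider two tame inertial types over $\mathbf Q_q$. The *principal* type is $\bigoplus_i\omega_1^{a_i}$. The *cuspidal* type is $\bigoplus_j\theta^{q^j}$, where $\theta=\omega_n^{\sum a_iq^{i-1}}$. Here $\omega_i$ is the Teichmüller lift of a fundamental character of level $i$.

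**Lemma 3.2.1.** *There is a nonzero $P_n\in\mathbf Z[X_1,\dots,X_n]$ with the following property. If $P_n(a)\not\equiv0\pmod q$ and $\bar\rho$ is semisimple, then the weight zero potentially crystalline lifting ring of $\bar\rho$, of either type, is zero or geometrically irreducible.*

*Proof.* By [LLHLM, Theorem 7.3.2] the ring is zero or a domain, for a polynomial that may depend on the ramification degree of the coefficients. We remove this dependence.

The special fibres of the local models in that theorem vary in a family of finite type over $\mathbf Z$. Their multiplicities are therefore bounded by some $e=e(n)$. Over unramified coefficients, the field of constants of the generic fibre consequently has degree at most $e$. For $q>e$ it is tame, and so is contained in a coefficient field of ramification degree $e!$. Applying the theorem over that field as well shows that the degree is $1$. ∎

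We call the types in Lemma 3.2.1 *generic*.

**Lemma 3.2.2.** *Two pure $n$-dimensional $p$-adic representations of $G_K$ are linked in each of the following cases.*

1. *The residue characteristic is not $p$, and both are potentially unramified.*
2. *Both are Fontaine–Laffaille of weight zero, with isomorphic reductions.*
3. *$K=\mathbf Q_p$, and both are potentially crystalline of weight zero, with the same generic type and the same semisimplified reduction.*
4. *Both correspond to unramified twists of the Steinberg representation, and have weight zero if the residue characteristic is $p$.*

*Proof.* The unramified and Fontaine–Laffaille lifting rings are smooth [CHT, §2.4], which gives (1) and (2). For (3), choose lattices with semisimple reduction and apply Lemma 3.2.1.

In (4), unramified twists do not affect linkage. After twisting, both representations are upper triangular with diagonal $1,\epsilon^{-1},\dots,\epsilon^{1-n}$, where $\epsilon$ is the cyclotomic character.

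Interpolate the first superdiagonals linearly in a variable $x$. Since $H^2(K,\mathbf Q_p(i))=0$ for $i\ge2$, we can fill in the remaining superdiagonals successively with polynomials in $x$. Adding linear families of cocycles recovers the given representations at $x=0$ and $x=1$.

Conjugation by a diagonal matrix makes this family integral over a Tate algebra $\mathcal O\langle x\rangle$, with trivial reduction over $K(\zeta_p)$. In residue characteristic $p$, all its specializations are ordinary with distinct weights, and hence semistable. Since $\mathcal O\langle x\rangle$ is a domain, the family lies on one component. ∎

### 3.3. Changes of weight and level

Fix distinct primes $n,n'\ge5$, and put $B=(nn')^2+1$.

Choose large primes $q_1,q_2>B$ split completely in $E$, and primitive prime divisors $t_i$ of $q_i^n-1$ and $t_i'$ of $q_i^{n'}-1$. Taking $q_2\equiv1\pmod{q_1t_1t_1'}$ makes the sets $\{q_i,t_i,t_i'\}$ disjoint. Choose cuspidal types $\mathfrak t_i,\mathfrak t_i'$ of dimensions $n,n'$, whose characters have orders divisible by $t_i,t_i'$ respectively, with $\mathfrak t_i$ generic. This is possible because the proportion of generic types tends to $1$ as $q_i\to\infty$.

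**Theorem 3.3.1.** *Let $\pi,\pi'$ be RACSDC of ranks $n,n'$, and suppose that their tensor product is regular. Suppose that above each place of $E^+$ dividing $q_i$, for $i=1,2$, there is a place where their types are $\mathfrak t_i,\mathfrak t'_i$. Then $\pi\boxtimes\pi'$ is automorphic and cuspidal.*

Call $(\pi,\pi')$ *good* if this conclusion holds. We begin with an observation that applies to every pair with these types.

**Lemma 3.3.2.** *For every $p$, the representation $\bar r_p(\pi)\otimes\bar r_p(\pi')$ is irreducible. It remains irreducible over $E(\zeta_p)$ if, at some absolutely unramified place above $p$, the tensor product is crystalline with Hodge–Tate weights in an interval of length less than $(p-1)/nn'$.*

*Proof.* Choose $i$ with $p\notin\{q_i,t_i,t_i'\}$. The $nn'$ characters of $\mathfrak t_i\otimes\mathfrak t_i'$ are distinct modulo $p$, and Frobenius permutes them transitively. This proves the first assertion.

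Reducibility over $E(\zeta_p)$ would give a self-twist by $\bar\epsilon^{(p-1)/d}$, with $d=n$ or $n'$. By Fontaine–Laffaille theory, after a twist the inertial characters have base $p$ digits in $[0,(p-1)/nn')$. The self-twist would add $(p-1)/d$ to every digit, which is impossible. ∎

All our extensions will be solvable and split above $q_1q_2$, so goodness is unchanged by them. Such extensions exist with arbitrary prescribed behaviour at finitely many other places [CHT, Lemma 4.1.2].

*Step 1: the weight.* Choose a large prime $\ell_0$ to which Lemma 3.3.2 applies. Pass to an extension, disjoint from the field cut out by the residual representations and $\zeta_{\ell_0}$, with the following property. At the places above $\ell_0$, and at the ramified places not above $q_1q_2$, the field is split over its real subfield, and the residual representations and $\bar\epsilon$ are trivial.

Apply (L2), using sums of powers of $\epsilon$ above $\ell_0$, keeping the types above $q_1q_2$, and taking unramified lifts elsewhere. After a further extension we obtain a field $E_0$ and forms $\pi_0,\pi_0'$ unramified outside $q_1q_2$. We take $\pi_0$ of weight zero, and $\pi_0'$ with Hodge–Tate weights $nj$ for $|j|\le(n'-1)/2$. Their tensor product has $nn'$ consecutive weights. By (L1), it suffices to show that $(\pi_0,\pi'_0)$ is good.

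There is also a weight zero RACSDC representation $\sigma_0$ with the same types as $\pi_0$, induced from a character of a cyclic degree $n$ extension inert above $q_1q_2$. To construct it, prescribe a character of the norm one torus at infinity and on the units above $q_1q_2$, and extend it to the idele class group of the torus. The pair $(\sigma_0,\pi_0')$ is good by cyclic base change and induction.

Enlarging $E_0$, we may assume that $\sigma_0$ is unramified outside $q_1q_2$, that $E_0/E_0^+$ is unramified at all finite places, and that $E_0^+\ne\mathbf Q$.

*Step 2: the field.* Let $S_0$ consist of the primes that are at most $B$ or ramify in $E_0$. Choose a large prime $\ell$ with $\ell\equiv-1\pmod{4p}$ for all primes $p\le B$. Each such $p$ is a square modulo $\ell$, whereas $-1$ is not. Let $M/\mathbf Q$ be a finite Galois extension containing $E_0(\zeta_\ell)$ and the fields cut out by the three mod $\ell$ representations.

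We claim that there is a cyclic totally real field $K$ with these properties:

* it is ramified at a single prime $p_1$, which splits completely in $M$;
* $q_1$ and $q_2$ split completely in $K$;
* every prime in $S_0\cup\{\ell\}$ has residue degree divisible by $[M:\mathbf Q]$.

Let $\Gamma\subset\mathbf Q^\times$ be generated by $S_0\cup\{\ell,q_1,q_2\}$. By Kummer theory there is an $m_0$ such that, for all $m$,
$$\mathrm{Gal}\bigl(M(\zeta_{2m},\Gamma^{1/m})/M(\zeta_{2m})\bigr)\supset m_0\,\mathrm{Hom}(\Gamma,\mu_m).$$
Take $m=m_0[M:\mathbf Q]$. Choose $p_1$ whose Frobenius sends $q_i\mapsto1$ and the other generators to $\zeta_m^{m_0}$. The degree $m$ subfield of $\mathbf Q(\zeta_{p_1})$ has the required properties. Put $E_1=E_0K$.

Fix a place $u$ of $E_1^+$, split in $E_1$ and not above any prime chosen so far. Consider the algebraic numbers $\gamma$ of degree $n$ over $E_1$ that have absolute value $1$ away from $u$, including at infinity, and valuations in $[-1,1]$ above $u$. There are finitely many, by Northcott's theorem. Choose a new prime $p_2$ split completely in $ME_1$ and in all the fields $E_1(\gamma)$.

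Put $S_1=S_0\cup\{p_1,p_2\}$. The field $E_1$ is unramified outside $S_1$, and its places above $S_1\cup\{\ell\}$ are split over $E_1^+$. Above $S_1$, the mod $\ell$ representations and $\bar\epsilon$ are trivial, so Steinberg lifts exist there.

*Step 3: auxiliary types.* Choose integers $a_i,a'_j\in[0,\ell^2)$ such that

* $a$ and $a'$ are congruent to $(1,0,\dots,0)$ modulo $\ell$;
* the $nn'$ sums $a_i+a_j'$ are distinct modulo $\ell^2$;
* $P_n(-a/\ell^2)\ne0$.

Among choices satisfying the first condition, the other two exclude a proportion $O(1/\ell)$.

There are finitely many nontrivial extensions $E'/E_1$ of degree at most $nn'$ that are unramified outside $S_1\cup\{q_1,q_2\}$. For each of them, choose a degree one place $w$ of $E_1$ that does not split completely in $E'$, has $q_w\equiv1\pmod{\ell^2}$, and has semisimple Frobenius in the three mod $\ell$ representations. Such places exist by Chebotarev's theorem. Indeed, take an element of $G_{E_1(\zeta_{\ell^2})}$ that is nontrivial on the Galois closure of $E'$, and raise it to a large power of $\ell$.

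Let $\mathcal W$ be the resulting set of places. We choose their residue characteristics to be large, distinct, and new. At $w\in\mathcal W$ there are diagonal lifts of types $\bigoplus\chi^{a_i}$ and $\bigoplus\chi^{a'_j}$, where $\chi=\omega_1^{(q_w-1)/\ell^2}$. The first type is generic, because $(q_w-1)a/\ell^2\equiv-a/\ell^2\pmod{q_w}$.

Let $\mathcal A$ be the finite set of weight zero RACSDC representations of $\mathrm{GL}_n(\mathbf A_{E_1})$ which

* are unramified twists of Steinberg above $S_1$;
* have the chosen types above $q_1q_2$ and at $\mathcal W$, and the dual types at the conjugate places;
* are unramified elsewhere.

By (L2), $\pi_0$ and $\sigma_0$ are congruent modulo $\ell$ to members $\pi_1$ and $\sigma_1$ of $\mathcal A$. Similarly, $\pi_0'$ is congruent to a form $\pi_1'$ of the same weight, with the chosen types above $q_1q_2$ and at $\mathcal W$, and no ramification outside these places and their conjugates.

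By (L1), the pair $(\sigma_1,\pi_1')$ is good, and it remains to prove that $(\pi_1,\pi_1')$ is good.

### 3.4. Adequacy

**Lemma 3.4.1.** *For every $\sigma\in\mathcal A$ and every prime $p$, the image of $G_{E_1(\zeta_p)}$ under $\bar r_p(\sigma)\otimes\bar r_p(\pi_1')$ is adequate.*

*Proof.* Suppose first that $p>B$. Then irreducibility suffices [Tho12, Appendix]. If $p\notin S_1\cup\{q_1,q_2\}$, apply Lemma 3.3.2 at a place above $p$ outside $\mathcal W\cup\mathcal W^c$.

If $p\in S_1\cup\{q_1,q_2\}$, reducibility would give a self-twist by a character cutting out one of the fields $E'$. At the corresponding $w\in\mathcal W$, the tensor product is a sum of characters that are distinct on inertia. It therefore has no nontrivial unramified self-twist. This contradicts the fact that $w$ does not split in $E'$.

Now suppose that $p\le B$. We first show that each factor is primitive. Its dimension is prime, so otherwise it permutes a set of lines transitively. Inertia at $\mathcal W\cup\mathcal W^c$ acts through an $\ell$-group, and so fixes these lines. The permutation action therefore defines one of the fields $E'$. At each $w\in\mathcal W$ the lines are the inertial eigenspaces, and Frobenius fixes them too. This is again a contradiction.

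The image of each factor contains $\mathrm{diag}(\zeta_\ell,1,\dots,1)$. By Clifford's theorem, the normal subgroup generated by this element is irreducible. It is primitive because its generators have order $\ell>n,n'$. The classification of such groups [Wag], [KM, Theorem 1.5] places it between a special linear and a general linear group, or between a special unitary and a unitary group, over a finite field. The unitary case requires a power of $p$ to be $-1$ modulo $\ell$, which we have excluded.

By Goursat's lemma, the joint image of $G_{E_1(\zeta_p)}$ therefore contains
$$\Gamma=\mathrm{SL}_n(k)\times\mathrm{SL}_{n'}(k')$$
as a normal subgroup of index prime to $p$, where $\#k,\#k'>\ell$.

For each factor, the semisimple elements span the matrix algebra, and $H^1$ with coefficients in that algebra vanishes [GHT, §11]. Each factor is also perfect with trivial Schur multiplier. The Künneth formula gives
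$$H^1(\Gamma,\overline{\mathbf F}_p)=H^2(\Gamma,\overline{\mathbf F}_p)=H^1(\Gamma,\mathrm{ad})=0,$$
and hence $H^1(\Gamma,\mathrm{ad}/\overline{\mathbf F}_p)=0$. The semisimple elements of $\Gamma$ span $\mathrm{ad}$. These facts imply adequacy. ∎

**Corollary 3.4.2.** *If $\sigma,\tilde\sigma\in\mathcal A$ are congruent modulo some prime, then $(\sigma,\pi_1')$ is good if and only if $(\tilde\sigma,\pi_1')$ is good.*

*Proof.* At every finite place, one of the cases of Lemma 3.2.2 applies to $r_p(\sigma)$ and $r_p(\tilde\sigma)$. Now apply Proposition 3.1.1 and Lemma 3.4.1. ∎

### 3.5. Connectedness, and the proof of Theorem 3.3.1

Since $n$ is odd, there is a definite unitary group $G/E_1^+$ attached to a division algebra of degree $n$ ramified exactly above $S_1$, and quasi-split at the other finite places. Let $\mathcal K\subset G(\mathbf A^\infty)$ be maximal compact, and hyperspecial outside $S_1$.

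Our types define an irreducible representation $\xi$ of $\mathcal K$, which factors through a product of groups $\mathrm{GL}_n(\mathbf F_q)$. None of the types has a self-twist, so $\xi$ remains irreducible on $\prod\mathrm{SL}_n(\mathbf F_q)$. Consider the functions
$$\varphi:G(E_1^+)\backslash G(\mathbf A^\infty)\to\xi^\vee,\qquad\varphi(gk)=k^{-1}\varphi(g).$$
By base change and descent [Clo], [CHT, §3.3], their systems of Hecke eigenvalues at the good split places are exactly those of $\mathcal A$.

Choose a CM coefficient field $\mathbf L$ containing these eigenvalues, over which $\xi$ is defined. Choose a stable $\mathcal O_{\mathbf L}$-lattice in $\xi^\vee$, and let $\mathcal S$ be the module of functions with values in it. The trace to $\mathbf Q$ of the Petersson product makes $\mathcal S$ a positive definite lattice. It is the orthogonal sum of its submodules supported at the points of
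$$Y=G(E_1^+)\backslash G(\mathbf A^\infty)/\mathcal K .$$

Let $e$ be the orthogonal projection onto the eigenspaces of those $\sigma$ for which $(\sigma,\pi'_1)$ is good. It is nonzero because of $\sigma_1$. By Corollary 3.4.2 it belongs to the integral Hecke algebra, so it preserves $\mathcal S$. We must show that $e=1$.

A positive definite lattice has a unique orthogonal decomposition into indecomposable sublattices [Kne]. So any two orthogonal projections preserving $\mathcal S$ commute. In particular, $e$ commutes with restriction to each point of $Y$.

Write $\mathcal K_u\,\mathrm{diag}(\varpi_u,1,\dots,1)\,\mathcal K_u=\coprod h_i\mathcal K_u$. Suppose that $\gamma\in G(E_1^+)$ stabilizes $g\mathcal K$, or carries $gh_i\mathcal K$ to $gh_j\mathcal K$. If $\gamma$ were not central, it would generate one of the fields $E_1(\gamma)$ of Step 2. That field is split above $p_2$, so it cannot embed in our division algebra. Hence $\gamma$ is central, and its determinant shows that it is a root of unity.

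It follows that the $gh_i$ have distinct images in $Y$. It also follows that all stabilizers are central, so they act trivially on $\xi$ because $\mathcal S\ne0$.

We may therefore write $(e\varphi)(g)=e_g\varphi(g)$ with $e_g\in\mathrm{End}(\xi^\vee)$. The values $\varphi(gh_i)$ can be prescribed independently. Since $e$ commutes with the Hecke operator $\varphi\mapsto\sum_i\varphi(\,\cdot\,h_i)$, we get $e_{gh_i}=e_g$. Thus $e_g$ is right invariant under $G(E^+_{1,u})$.

By strong approximation, $e_g$ is invariant under $G^{\mathrm{der}}(\mathbf A^\infty)$. It then commutes with $\prod\mathrm{SL}_n(\mathbf F_q)$, and is a scalar. Consequently
$$e_g=\sum_\chi a_\chi\,\chi(\det g),$$
where $\chi$ runs over everywhere unramified automorphic characters of $\mathrm U(1)$ of finite order.

If $e\ne1$, some eigenform $\varphi$ satisfies $\sum_\chi a_\chi(\chi\circ\det)\varphi=0$. The places in $\mathcal W$ prevent a member of $\mathcal A$ from having an unramified self-twist. So the forms $(\chi\circ\det)\varphi$ have distinct eigenvalues, and every $a_\chi$ vanishes. This contradicts $e\ne0$. Hence $e=1$, and Theorem 3.3.1 follows. ∎

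## 4. Tensor products of tempered representations

We first recover the local information that Theorem 2.1.2 omits. We then apply that theorem twice.

### 4.1. The remaining places

**Lemma 4.1.1.** *Let $\tau,\tau'$ be tempered, of ranks $d,d'$ with $dd'\le N$. Let $\mathcal F$ be a family of rank $2N-1$ and gap at least $\kappa(N,E)$. Suppose that $(\tau\chi\boxtimes\tau',\pi)$ is nice for all $\pi\in\mathcal F$ and all $\chi$ of finite order. Then there is a unitary isobaric $\Sigma$ such that*

* *$\Sigma_w\cong\tau_w\boxtimes\tau'_w$ at every place not above $\mathcal Q$, including the infinite places;*
* *$\gamma(s,\Sigma_w,\psi_w)=\gamma(s,\tau_w\times\tau'_w,\psi_w)$ above $\mathcal Q$.*

*Proof.* Apply Theorem 2.1.2 to the sum of $\tau\boxtimes\tau'$ and $N-dd'$ trivial characters. Since $L^T(s,\tau\times\tau')$ does not vanish at $1$, the resulting representation contains at least $N-dd'$ trivial summands. Remove that many to obtain $\Sigma$.

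For any unitary Hecke character $\chi$, compare the functional equations of $L(s,\Sigma\otimes\chi)$ and $L(s,\tau\chi\times\tau')$. The products of their gamma factors above $\mathcal Q\cup\{\infty\}$ agree. If $\chi$ is highly ramified above $\mathcal Q$, the finite factors cancel by stability. The exponents of $\Sigma_\infty$ have absolute value less than $1/2$, so the two archimedean $L$-factors have the same poles.

Since $E$ is CM, we may take $\chi_w=(z/|z|)^{l_w}$ with arbitrary integers $l_w$. Fix an infinite place $w$, and write the difference of the two parameters there as $\sum_j\pm(z/|z|)^{k_j}|z|_{\mathbf C}^{\mu_j}$. In the group ring $\mathbf Z[\mathbf C]$, put
$$G(l)=\sum_j\pm\bigl[\mu_j+|k_j+l|/2\bigr].$$
Varying $l_w$ alone shows that $G(l)$ is constant. Letting $l\to\infty$ shows that it is zero. Therefore
$$0=G(l+1)+G(l-1)-\bigl([\tfrac12]+[-\tfrac12]\bigr)G(l)=\bigl([\tfrac12]-[-\tfrac12]\bigr)\sum_{k_j=-l}\pm[\mu_j].$$
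So the two parameters agree at $w$.

Finally, take $\chi$ trivial at one place above $\mathcal Q$ and highly ramified at the others. This gives the assertion about gamma factors. ∎

### 4.2. Proof of Theorem B

Choose $N\ge\max(3,dd')$ with $n=2N-1$ prime. Then choose $N'\ge dn$ with $n'=2N'-1$ prime. Take $\mathcal Q=\{q_1,q_2\}$ and types as in §3.3, with $\tau'$ unramified above $\mathcal Q$.

Let $\mathcal F,\mathcal F'$ be families of ranks $n,n'$ with these types and with sufficiently large gaps. Choose the integers $k_{w,i}$ of $\mathcal F$ large and positive compared with the archimedean parameters of $\tau$ and $\tau'$. Choose the gap of $\mathcal F'$ larger than every $k_{w,1}-k_{w,n}$. By Theorem 3.3.1, $\pi\boxtimes\pi'$ is cuspidal for all $\pi\in\mathcal F$ and $\pi'\in\mathcal F'$.

Fix $\pi\in\mathcal F$ and a character $\chi$ of finite order. For every $\pi'\in\mathcal F'$ and every $\chi'$ of finite order, the pair $(\tau\chi\chi'\boxtimes\pi,\pi')$ has the local factors of $L(s,\tau\chi\chi'\times(\pi\boxtimes\pi'))$. It is nice because $nn'>d$. So Lemma 4.1.1, applied to $\tau\chi$ and $\pi$, gives a representation $\Sigma$.

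Since $\tau'$ is unramified above $\mathcal Q$, the pair $(\tau\chi\boxtimes\tau',\pi)$ has the same partial $L$-function and gamma factors as $\Sigma\times\tau'$. This $L$-function is entire, because the archimedean parameters prevent any constituent of $\Sigma$ from being a twist of $\tau'^\vee$ by $|\det|^{it}$. So the pair is nice.

A second application of Lemma 4.1.1 shows that $\tau\boxtimes\tau'$ is automorphic away from $\mathcal Q$. Repeat the argument with a disjoint choice of $\mathcal Q$, and apply strong multiplicity one. ∎

## 5. The Sato–Tate measure

In this section we show that the tensor powers of the automorphic representation attached to $A$ decompose as the representation theory of $\mathrm{USp}(4)$ predicts.

### 5.1. A ring of automorphic representations

Let $\mathbf T$ be the maximal torus of $\mathrm{USp}(4)$, with character group $X=\mathbf Z^2$ and Weyl group $W$ of order $8$. The representation ring is
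$$R_0=\mathbf Z[X]^W=\mathbf Z[x,y],$$
where $x,y$ are the irreducible characters of degrees $4,5$. Write $s_\nu$ for the sum over the orbit of $\nu\in X$. Put $\mathrm{Tr}=\sum_{w\in W}w$, and let $\int$ denote integration against the Haar probability measure of $\mathbf T$.

The Weyl denominator $\Delta$ is real on $\mathbf T$. The Sato–Tate measure has density $\Delta^2/8$.

**Theorem 5.1.1.** *Let $\Pi$ be a tempered cuspidal representation of $\mathrm{GL}_4(\mathbf A_E)$, with $E$ a CM field. Suppose that $\wedge^2\Pi=1\boxplus\Pi_5$, and that the Satake parameters of $\Pi$ are elements $t_v\in\mathbf T$. Suppose that, for each nonzero $a\in R_0$, the set of $v$ with $a(t_v)=0$ has density zero.*

*Then for every irreducible representation $r$ of $\mathrm{USp}(4)$ there is a cuspidal representation with Satake parameters $r(t_v)$ at all places where $\Pi$ is unramified.*

The representation $\wedge^2\Pi$ exists and is tempered by [Kim]. Let $\mathcal B$ be the set of cuspidal constituents of the representations $\Pi^{\boxtimes i}\boxtimes\Pi_5^{\boxtimes j}$. By Theorem B, the free abelian group $R$ on $\mathcal B$ is a commutative ring. Duality gives an involution $\alpha\mapsto\bar\alpha$, and $x\mapsto\Pi$, $y\mapsto\Pi_5$ makes $R$ an $R_0$-algebra.

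Write $\langle\alpha\rangle$ for the coefficient of the trivial representation in $\alpha$. By Rankin–Selberg theory, $\mathcal B$ is orthonormal for $\langle\alpha\bar\beta\rangle$, and
$$\langle\alpha\rangle=\lim_{s\to1^+}\frac{\sum_v\mathrm{tr}_v(\alpha)\,q_v^{-s}}{\sum_vq_v^{-s}},\tag{5.1.2}$$
where $\mathrm{tr}_v$ is the trace of the Satake parameter. Put $\|\alpha\|^2=\langle\alpha\bar\alpha\rangle$.

A square summable family of integers has finite support. This gives the following principle, which we use twice.

> $(\ast)$ Every additive map $R\to\mathbf Z$ that is $O(\|\alpha\|)$ has the form $\alpha\mapsto\langle\zeta\alpha\rangle$ for some $\zeta\in R$.

**Lemma 5.1.3.**

1. *The ring $R$ is reduced, and is torsion free of finite rank over $R_0$. Every $R_0$-algebra map from $R$ to an algebraic closure of $\mathrm{Frac}\,\mathbf Z[X]$ has image in $\mathbf Z[X]$.*
2. *We have $\langle y\rangle=0$ and $\langle x^2\rangle=\langle y^2\rangle=1$.*

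*Proof.* (1) By (5.1.2), an element of $R$ whose traces vanish on a set of density one is zero. So $R$ is reduced and torsion free.

The polynomials of degree at most $k$ in $x,y$ lie in the span of $O(k^2)$ orbit sums. Each orbit sum has norm at most $8$, and so involves at most $64$ members of $\mathcal B$. Thus the monomials of degree at most $k$ have $O(k^2)$ constituents in all. Multiplying an $R_0$-independent subset of $R$ by these monomials now bounds its size.

If $\beta\in\mathcal B$ occurs in $x^iy^j$, then each $\mathrm{tr}_v(\beta)$ equals $f(t_v)$ for some subsum $f$ of the weights of $x^iy^j$. So $\beta$ is a root of $\prod_f(Y-f)\in R_0[Y]$. This proves the last assertion.

(2) It suffices to show that $\Pi_5$ is cuspidal. Otherwise $\Pi_5=\sigma\boxplus\sigma'$, with $\sigma$ of rank $1$ or $2$. The symmetric square of $x$ is the exterior square of $y$, so
$$\Pi\boxtimes\Pi=1\boxplus\Pi_5\boxplus\wedge^2\sigma\boxplus(\sigma\boxtimes\sigma')\boxplus\wedge^2\sigma'.$$
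This contains a character $\chi$, namely $\sigma$ or $\wedge^2\sigma$, in addition to the first summand. Since $\Pi$ is cuspidal, $\chi\ne1$ and $\Pi\cong\Pi\otimes\chi$. Then $x(t_v)=0$ on a set of positive density, a contradiction. ∎

### 5.2. The density

**Lemma 5.2.1.** *There is an $R_0$-linear map $\alpha\mapsto P_\alpha$ from $R$ to $R_0$ such that $\langle\alpha\,\mathrm{Tr}f\rangle=\int fP_\alpha$ for all $f\in\mathbf Z[X]$.*

*Proof.* By (5.1.2), the functional $f\mapsto\langle\alpha\,\mathrm{Tr}f\rangle$ is given by a $W$-invariant measure $\mu_\alpha$ with integral Fourier coefficients. We have $\mu_1\ge0$. By Cauchy–Schwarz, $\mu_\alpha$ has a density with respect to $\mu_1$, of $L^2$-norm $O(\|\alpha\|)$.

Cohen's theorem [Coh] says that a measure with integral Fourier coefficients is a finite integral combination of characters times Haar probability measures of closed subgroups. Thus $\mu_\alpha=P_\alpha\,dt+\nu_\alpha$. Here $P_\alpha\in R_0$, and $\nu_\alpha$ has integral total mass and is supported on finitely many proper closed subgroups.

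By $(\ast)$, there is a $\zeta\in R$ with $\nu_\alpha(\mathbf T)=\langle\zeta\alpha\rangle$ for all $\alpha$. Choose a nonzero $a\in R_0$ vanishing on the support of $\nu_1$. Then $\nu_{a\alpha}=a\nu_\alpha=0$ for all $\alpha$, so $a\zeta=0$ and hence $\zeta=0$. The positive measure $\nu_1$ therefore has mass zero, and every $\nu_\alpha$ vanishes. ∎

**Proposition 5.2.2.** *The Newton polygon of $P_1$ is contained in that of $\Delta^2$.*

*Proof.* Let $c_1,\dots,c_k:R\to\mathbf Z[X]$ be the maps of Lemma 5.1.3. There are unique rational functions $Q_i$ with
$$P_\alpha=\sum_iQ_i\,c_i(\alpha),$$
and $W$ permutes the pairs $(c_i,Q_i)$.

For generic $t\in\mathbf T$, the map $\alpha\mapsto P_\alpha(t)$ is a positive functional on the algebra with involution $R\otimes_{R_0,t}\mathbf C\cong\mathbf C^k$. Hence, whenever $Q_i\ne0$, the map $c_i$ respects the involutions and $Q_i\ge0$ on $\mathbf T$. In particular,
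$$\int|c_i(\alpha)|^2Q_i\le8\|\alpha\|^2 .$$

Fix such an $i$, and let $W_i$ be the stabilizer of $c_i$. Suppose that $f\in\mathbf Z[X]$ satisfies $\int|f|^2/Q_i<\infty$. By Cauchy–Schwarz and $(\ast)$, there is a $\zeta\in R$ with $\int f\,c_i(\alpha)=\langle\zeta\alpha\rangle$ for all $\alpha$.

Multiplying $\alpha$ by elements of $R_0$ shows that $P_{\zeta\alpha}=\mathrm{Tr}(f\,c_i(\alpha))$. Comparing the coefficients of $c_i$ gives $Q_i\,c_i(\zeta)=\sum_{w\in W_i}wf$. Therefore $\mathrm{Tr}(f/Q_i)\in R_0$.

The same holds for every monomial multiple of $f$. So $f/Q_i$ lies in the inverse different of $\mathbf Q[X]$ over $\mathbf Q[x,y]$. The Jacobian of $(x,y)$ in logarithmic coordinates is $\pm\Delta$, and hence
$$\Delta f/Q_i\in\mathbf Q[X].\tag{5.2.3}$$

Write the numerator of $Q_i$, in lowest terms, as $\prod g_j^{m_j}$ with the $g_j$ irreducible. If $m_j$ is odd, then $g_j$ has only finitely many zeros on $\mathbf T$, because $Q_i$ cannot change sign across an arc. Choose $h\in\mathbf Z[X]$ prime to all the $g_j$ and vanishing to high order at these finitely many algebraic points.

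By Łojasiewicz's inequality, $f=h\prod g_j^{\lfloor m_j/2\rfloor}$ satisfies $\int|f|^2/Q_i<\infty$. Now (5.2.3) shows that $g_j^{\lceil m_j/2\rceil}$ divides $\Delta$. So $\Delta^2/Q_i$ is a Laurent polynomial.

This Laurent polynomial has rational coefficients and is real on $\mathbf T$. Its Newton polygon is therefore symmetric, and contains $0$. Consequently the degree of $Q_i$ in any direction is at most that of $\Delta^2$. The same is then true of $P_1=\sum Q_i$. ∎

*Proof of Theorem 5.1.1.* We show that $P_1=\Delta^2$. The Newton polygon of $\Delta^2$ is the convex hull of $W\cdot(4,2)$.

Decompose $P_1=P^++P^-$ into its even and odd parts under $t\mapsto-t$. Since $P_1\ge0$, we have $|P^-|\le P^+$ on $\mathbf T$.

By Lemma 5.1.3(2), the densities $P_1$ and $\Delta^2$ give the same integrals to $1,y,x^2,y^2$. So their coefficients agree at $(0,0),(1,1),(2,0),(2,2)$. By Proposition 5.2.2,
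$$P^+-\Delta^2=a\,s_{(3,1)}+b\,s_{(4,0)}+c\,s_{(3,3)}+d\,s_{(4,2)}.$$

The right side is nonnegative wherever $\Delta$ vanishes. We evaluate it at six such points $(e^{i\vartheta_1},e^{i\vartheta_2})$.

| $(\vartheta_1,\vartheta_2)$ | value |
|---|---|
| $(0,0)$ | $8a+4b+4c+8d$ |
| $(\pi,0)$ | $-8a+4b-4c+8d$ |
| $(\pi/2,0)$ | $4b$ |
| $(\pi/6,\pi/6)$ | $-2b-2d$ |
| $(\pi/4,0)$ | $-2\sqrt2\,c-4d$ |
| $(3\pi/4,0)$ | $2\sqrt2\,c-4d$ |

The first four rows give $b+2d\ge0$, $b\ge0$ and $b+d\le0$, so $b=d=0$. The last two rows then give $c=0$, and the first two give $a=0$. Thus $P^+=\Delta^2$.

Now $|P^-|\le\Delta^2$ on $\mathbf T$, so $\Delta^2$ divides $P^-$. By Proposition 5.2.2 the quotient is constant. It is also odd, and hence zero.

It follows that $\langle\cdot\rangle$ restricts on $R_0$ to integration over $\mathrm{USp}(4)$. The character of an irreducible $r$ therefore has norm $1$ in $R$, and is $\pm$ a member of $\mathcal B$. Its rank is positive, so the sign is $+$. Taking Satake parameters is a ring homomorphism to virtual multisets, so this cuspidal representation has parameters $r(t_v)$. ∎

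### 5.3. Proof of Theorem A

By [BCGP21, Theorem 9.2.8 and the proof of Theorem 9.3.1], there is a totally real Galois extension $F'/F$ with the following property. For every intermediate field $K$ with $F'/K$ solvable, $A_K$ corresponds at all places to a cuspidal representation $\Pi_K$ of $\mathrm{GL}_4(\mathbf A_K)$ of symplectic type. In the unitary normalization its multiplier is trivial, and it is tempered by the purity of $H^1(A)$.

The $\ell$-adic image of $A$ is open in $\mathrm{GSp}_4(\mathbf Q_\ell)$ [Ser86]. If $a\in R_0$ is nonzero, then $a(t)a(-t)$ defines a nonzero regular class function on $\mathrm{GSp}_4$. Its zero set has Haar measure zero. By Chebotarev's theorem, the density hypothesis of Theorem 5.1.1 holds over every finite extension of $F$. In particular, solvable base changes of $\Pi_K$ have no self-twists and remain cuspidal.

Fix $r\ne1$. Theorem 5.1.1 gives a cuspidal representation $\Sigma_E$ with Satake parameters $r(\theta_v)$ over each multiquadratic CM extension $E$ of $K$. We descend these to $K$.

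Put $K_i=K(\sqrt{-p_i})$, where $p_i$ runs over the large primes, and let $\eta_1$ be the character of $K_1/K$. Let $\Sigma$ be a descent of $\Sigma_{K_1}$ to $K$. Comparing over $K_1K_i$ shows that $\Sigma_{K_i}$ is the base change of $\Sigma\otimes\eta_1^{e_i}$, for some $e_i\in\{0,1\}$. Comparing over $K_iK_j$ shows that $e_i=e_j$ for $i,j\ne1$, because $\Sigma_{K_1K_iK_j}$ is cuspidal.

So one twist $\Sigma_K$ of $\Sigma$ descends all the $\Sigma_{K_i}$. Every finite place of $K$ splits in some $K_i$, so $\Sigma_K$ has Satake parameters $r(\theta_v)$.

By Brauer's theorem, the trivial character of $\mathrm{Gal}(F'/F)$ can be written as $\sum_jn_j\,\mathrm{Ind}\,\chi_j$, where $\chi_j$ is a character of a solvable subgroup with fixed field $F_j$. Omitting the places above those of bad reduction, we obtain
$$L(s,A,r)=\prod_jL(s,\Sigma_{F_j}\otimes\chi_j)^{n_j}.$$
Each $\Sigma_{F_j}$ is unitary and cuspidal, of rank $\dim r>1$. So each $L(s,\Sigma_{F_j}\otimes\chi_j)$ is entire, and is nonzero for $\mathrm{Re}\,s\ge1$ [JS]. This proves (1).

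Part (2) follows from (1) by Serre's criterion [Ser68, Appendix to Chapter I]. ∎
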